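\documentclass[12pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\G{\mathcal{G}}
\def\H{\mathcal{H}}
\def\S{\mathcal{S}}
\def\T{\mathcal{T}}
\def\U{\mathcal{U}}
\def\V{\mathcal{V}}
\def\W{\mathcal{W}}
\def\X{\mathcal{X}}
\def\Z{\mathcal{Z}}
\def\SS{\mathbb{S}}
\def\XX{\mathbb{X}}
\def\Hom{\operatorname{Hom}}
\def\sHom{\operatorname{\underline{Hom}}}
\def\Ext{\operatorname{Ext}}
\def\End{\operatorname{End}}
\def\mod{\operatorname{mod}}
\def\smod{\operatorname{\underline{mod}}}
\def\coh{\operatorname{coh}}
\def\add{\operatorname{add}}
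\def\Filt{\operatorname{Filt}}
\def\thick{\operatorname{thick}}
\def\nil{\operatorname{nil}}

\begin{document}

\title{Hom-configurations beyond Dynkin type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider maximal Hom-free sets of bricks in the negative cluster categories of hereditary algebras and weighted projective lines, over any field $k$. We prove that such a set has either $n$ or $\max(|k|,\aleph_0)$ elements, where $n$ is the rank of the Grothendieck group. The finite ones are exactly the simple-minded systems. They correspond to simple-minded collections in a fundamental domain, locally finite combinatorial configurations, sincere acyclic Hom-free sets and, for algebras, positive noncrossing partitions. We then turn to self-injective algebras over an algebraically closed field. We show that every simple-minded system is the image of the simple modules under a stable equivalence, and that over a tame algebra every finite combinatorial configuration is a simple-minded system.
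\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field. Let $\H$ be either the category $\mod H$ of finite-dimensional modules over a finite-dimensional hereditary $k$-algebra $H$, or the category $\coh\XX$ of coherent sheaves on a weighted projective line. Let $\D$ be its bounded derived category, with shift $[1]$ and Serre functor $\SS=\tau[1]$, and let $n$ be the rank of $K_0(\D)$. For $w\geq1$, the orbit category $\C=\D/\SS[w]$ is triangulated \cite{Keller}.

We study the $w$-Hom-configurations of $\C$. For $w=1$ these are the maximal Hom-free sets of bricks in $\D/\tau[2]$. Coelho Sim\~oes \cite{CS} classified them when $H$ is the path algebra of a Dynkin quiver, where every indecomposable object is a brick. She put them in bijection with certain $\Hom_{\leq0}$-configurations of Buan, Reiten and Thomas \cite{BRT}, with the periodic combinatorial configurations of Riedtmann \cite{Riedtmann}, with sincere Hom-free sets of modules, and with positive noncrossing partitions.

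Iyama and Jin \cite{IJ} treated all $w$ in Dynkin type. Coelho Sim\~oes, Pauksztello and Ploog \cite{CSPP} treated all $w$ and all acyclic quivers over an algebraically closed field. They did so by replacing Hom-configurations with simple-minded systems, which are required to generate $\C$ under extensions. This is much stronger than maximality: already for the Kronecker quiver there are combinatorial configurations which do not generate. Their theorem therefore does not describe the Hom-configurations or the combinatorial configurations outside Dynkin type. We show that generation is a consequence of maximality and finiteness, and that the whole list of \cite{CS} survives.

\begin{thm}\label{main}
For every field $k$, every $\H$ as above and every $w\geq1$, there are bijections between:
\begin{enumerate}
\item finite $w$-Hom-configurations in $\C$;
\item simple-minded collections of $\D$ contained in the fundamental domain $\E$;
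\item $w$-combinatorial configurations in $\D$ with finitely many objects in each degree;
\item sincere acyclic $w$-Hom-free sets contained in $\H\cup\H[1]\cup\dots\cup\H[w-1]$;
\item when $\H=\mod H$, positive $w$-noncrossing partitions of the Weyl group of $H$;
\item $w$-simple-minded systems in $\C$.
\end{enumerate}
The sets in $(1)$ and $(6)$ coincide. Every $w$-Hom-configuration, finite or not, has either exactly $n$ or exactly $\max(|k|,\aleph_0)$ elements.
\end{thm}

For acyclic quivers over an algebraically closed field, the correspondences among (2), (4), (5) and (6) are essentially those of \cite{CSPP}. What is added is (1), (3), the count of elements, arbitrary base fields and weighted projective lines. Up to derived equivalence, our two families contain all connected hereditary categories with a tilting object \cite{HRe}.

Combinatorial configurations also make sense in the stable category of any self-injective algebra, where they are called weakly simple-minded systems \cite{KL}. In finite representation type they are simple-minded systems \cite{KL}, and they come from self-injective algebras \cite{BLR,CKL}. Two questions arise in general; see \cite[Section 4]{CX} for a recent account. The first is whether every simple-minded system is the image of the simple modules under a stable equivalence. This is the reconstruction problem of Rickard and Rouquier \cite{RR}, or the simple-image problem of \cite{CKL}. The second is Zhang's conjecture that every finite weakly simple-minded system is a simple-minded system, which Zhang proved for domestic Brauer graph algebras (see \cite{Zhang,CX}). We settle the first question for all self-injective algebras, and the second for all tame ones.

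\begin{thm}\label{main2}
Let $A$ be a finite-dimensional self-injective algebra over an algebraically closed field.
\begin{enumerate}
\item Every simple-minded system in $\smod A$ is the image of the set of simple $B$-modules under a triangle equivalence $\smod B\to\smod A$, where $B$ is a finite-dimensional self-injective algebra. The equivalence is given by a bimodule which is projective on each side.
\item If $A$ is tame, every finite combinatorial configuration in $\smod A$ is a simple-minded system.
\end{enumerate}
\end{thm}

Theorem \ref{main} also gives Zhang's conjecture for the trivial extensions of all hereditary and canonical algebras, including the wild ones. We do not prove it for arbitrary wild algebras; \ref{remains} says what is left.

Our main tool is to deform an object until it becomes orthogonal to a given set. Asai \cite{Asai} used this idea for single bricks, to show that maximal finite semibricks of modules consist of open bricks; see also his related result on torsion classes over hereditary algebras \cite{Asai2}. The truncation used for \ref{main2} is close to that of Fushimi \cite{Fushimi}, who realised $w$-simple-minded systems by self-injective dg algebras for $w\geq2$ in characteristic zero.

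Section \ref{sectool} contains the deformation argument. Section \ref{secsmc} identifies (1) with (2) and counts elements. Sections \ref{secsincere} and \ref{secnc} deal with (4) and (5), and Section \ref{secriedtmann} with (3) and (6). Theorem \ref{main2} is proved in Section \ref{secself}.

\section{Deformations of Hom-free sets -- the main tool}\label{sectool}

We begin with notation. Put $\kappa=\max(|k|,\aleph_0)$, which is the cardinality of the algebraic closure $\bar k$. We write $(-)^*$ for the $k$-dual and $\Filt$ for closure under extensions. A \emph{brick} is an object whose endomorphism ring is a division ring. Over a field which is not algebraically closed, $\XX$ denotes an exceptional curve in the sense of Lenzing.

We use the following standard facts (see \cite{GL,Lenzing} for sheaves). The category $\H$ is hereditary, so each indecomposable object of $\D$ is $M[d]$ with $M\in\H$; we call $d$ its \emph{degree}. Nonzero objects of $\H$ have nonzero class in $K_0(\D)$. We have $\D\simeq K^b(\operatorname{proj}\Lambda)$ for a finite-dimensional algebra $\Lambda$ of finite global dimension, where $\Lambda=H$, or $\Lambda$ is a canonical algebra whose simple modules lie in $\H\cup\H[1]$. For an indecomposable $M\in\H$, the object $\SS M$ is an injective module if $M$ is projective, and has degree $1$ otherwise. The category $\coh\XX$ has no nonzero projectives or injectives.

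Put $F=\SS[w]$, and let $\E$ consist of the indecomposable objects of degrees $0,\dots,w$, other than the $I[w]$ with $I$ injective. These are the indecomposables of nonnegative degree which are not $F$ of such an object, so $\E$ is a fundamental domain for $F$. We identify the indecomposables of $\C$ with the elements of $\E$. The first lemma is standard (cf.\ \cite[Lemma 3.4]{IJ}).

\begin{lemma}\label{hom}
Let $X,Y\in\E$. Then $\Hom_\D(F^mX[i],Y)=0$ for $m\geq1$ and $i\geq0$. For $0\leq i<w$,
\[
\Hom_\C(X[i],Y)\simeq\Hom_\D(X[i],Y)\oplus\Hom_\D(Y[w-i],X)^*.
\]
\end{lemma}

\begin{proof}
For $m\geq1$, the object $F^mX[i]$ has degree greater than $w$, or is $I[w]$ with $I$ injective. The image of a map starting at $I$ is injective, so the first claim follows. The left-hand side of the formula is $\bigoplus_{m\in\mathbb Z}\Hom_\D(F^mX[i],Y)$. By Serre duality the summand for $m=-p<0$ is dual to $\Hom_\D(F^{p-1}Y[w-i],X)$, which vanishes for $p\geq2$.
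\end{proof}

\begin{definition}
Let $1\leq v\leq\infty$. A set $\T$ of pairwise non-isomorphic bricks in a triangulated category is \emph{$v$-Hom-free} if $\Hom(X,Y)=0$ for distinct $X,Y\in\T$, and $\Hom(X[i],Y)=0$ for all $X,Y\in\T$ and $0<i<v$. We write \emph{Hom-free} for $1$-Hom-free. A \emph{$w$-Hom-configuration} is a maximal $w$-Hom-free set in $\C$.
\end{definition}

We write a subset of $\E$ as $\T=\bigsqcup_{d=0}^w\T_d[d]$ with $\T_d\subseteq\H$. For $\S\subseteq\H$, let $\S^\perp$ consist of the $N\in\H$ with $\Hom(\S,N)=0=\Ext^1(\S,N)$, and define ${}^\perp\S$ dually. Both are \emph{wide}, that is, closed under kernels, cokernels and extensions. Finally, put
\[
\Z(\T)=\{Y\in\D\mid\Hom_\C(X[i],Y)=0=\Hom_\C(Y[i],X)\text{ for }X\in\T,\ 0\leq i<w\}.
\]
This subcategory is closed under extensions, direct summands and $F^{\pm1}$. The next lemma is immediate from \ref{hom}, since there are no maps from higher to lower degree.

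\begin{lemma}\label{criterion}
\begin{enumerate}
\item A subset $\T$ of $\E$ is $w$-Hom-free in $\C$ if and only if it is $\infty$-Hom-free in $\D$. This holds if and only if each $\T_d$ is Hom-free and $\T_j\subseteq\T_i^\perp$ for $i<j$.
\item An object $Y\in\add\E$ lies in $\Z(\T)$ if and only if $\Hom_\D(X[i],Y)=0=\Hom_\D(Y[i],X)$ for all $X\in\T$ and $i\geq0$. For $Y=N[d]$ with $N\in\H$, this means that $N\in\T_i^\perp$ for $i<d$, that $N\in{}^\perp\T_j$ for $j>d$, and that $\Hom(\T_d,N)=0=\Hom(N,\T_d)$.
\end{enumerate}
\end{lemma}

We will use an observation of Happel and Ringel \cite{HR} twice.

\begin{lemma}\label{image}
If $I$ is the image of a map $Y\to Y'$ in $\H$, there is an exact sequence $0\to Y\to I\oplus E\to Y'\to0$.
\end{lemma}

\begin{proof}
The map $\Ext^1(Y'/I,Y)\to\Ext^1(Y'/I,I)$ is onto. So $0\to I\to Y'\to Y'/I\to0$ is the pushout of a sequence $0\to Y\to E\to Y'/I\to0$, and the pushout square gives the claim.
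\end{proof}

\begin{lemma}\label{maximal}
A $w$-Hom-free set $\T$ in $\C$ is maximal if and only if $\Z(\T)=0$.
\end{lemma}

\begin{proof}
Any object which can be added to $\T$ lies in $\Z(\T)$. Conversely, suppose $\Z(\T)\neq0$. Choose an indecomposable $Y=N[d]$ in $\Z(\T)$ with $\dim\End(N)$ minimal; we may assume $Y\in\E$. Suppose $N$ has a nonzero non-invertible endomorphism $N\xrightarrow{p}I\xrightarrow{j}N$, with image $I$. Then $I[d]\in\Z(\T)$ by \ref{image}. The map $\End(I)\to\End(N)$, $g\mapsto jgp$, is injective and misses the identity. An indecomposable summand of $I$ then contradicts minimality. So $Y$ is a brick, and $\T\sqcup\{Y\}$ is $w$-Hom-free by \ref{criterion}.
\end{proof}

A \emph{cycle} in $\T_d$ is a sequence of distinct elements $X_1,\dots,X_r$, with $r\geq1$, such that $\Ext^1(X_a,X_{a+1})\neq0$ for all $a$ modulo $r$. We call $\T$ \emph{acyclic} if no $\T_d$ contains a cycle.

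\begin{prop}\label{deform}
A $w$-Hom-configuration with fewer than $\kappa$ elements is acyclic.
\end{prop}

\begin{proof}
Let $\T$ be $w$-Hom-free with $|\T|<\kappa$, and let $X_1,\dots,X_r$ be a cycle in $\T_d$. We construct a nonzero object of $\Z(\T)$. Put $M=\bigoplus_aX_a[d]$, and let $\xi\colon M\to M[1]$ be the sum of nonzero classes $\xi_a\in\Ext^1(X_a,X_{a+1})$.

Represent $M$ by a bounded complex $(P,\partial)$ of finitely generated projective $\Lambda$-modules, and $\xi$ by a cocycle $\partial_1\in\Hom^1(P,P)$. There is a differential
\[
\partial_t=\partial+t\partial_1+t^2\partial_2+\cdots
\]
on $P_t=P\otimes_kk[[t]]$. Indeed, the obstruction to choosing $\partial_s$ is the class of the cocycle $\sum_{0<a<s}\partial_a\partial_{s-a}$ in $\Hom_\D(M,M[2])=0$.

Let $U=F^mX[i]$, with $X\in\T$, $m\in\mathbb Z$ and $0\leq i<w$. Then $\Hom_\D(U,M)=0$ unless $U=X_a[d]$ for some $a$. In that case $\Hom_\D(U,M)$ is the division ring $\End(X_a)$, and $\xi_a\neq0$. So composition with $\xi$ is always injective on $\Hom_\D(U,M)$.

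Let $f=f_0+tf_1+\cdots$ be a $0$-cocycle of $\Hom^\bullet(U,P_t)$. The coefficient of $t$ in the cocycle equation says that $\xi\circ[f_0]=0$. Hence $f_0$ is a coboundary, and $f$ is cohomologous to $t$ times a cocycle. Nakayama's lemma gives $H^0\Hom^\bullet(U,P_t)=0$. The dual argument, using $\xi_{a-1}\neq0$, gives $H^0\Hom^\bullet(P_t,U'\otimes k[[t]])=0$ for $U'=F^mX[-i]$.

Let $V$ be the affine $k$-scheme of all differentials on the graded module $P$. Then $\partial_t$ is a $k((t))$-point of $V$; let $V_0$ be the closure of its image. Each of the vanishing conditions above defines an open subset of $V$ which meets the irreducible set $V_0$. For a fixed $X$, only finitely many of the conditions are nontrivial, because the degree of $F^mX$ tends to $\pm\infty$ with $m$. So we have fewer than $\kappa$ dense open subsets of $V_0$.

These have a closed point $x$ in common. Indeed, by Noether normalisation it suffices to find a point of $\bar k^e$ outside fewer than $|\bar k|$ hypersurfaces, and its coordinates can be chosen one at a time.

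The residue field $k'$ of $x$ is finite over $k$. Let $Y$ be $P\otimes_kk'$ with the differential $x$, viewed as a complex of $\Lambda$-modules. Restriction of scalars is both right and left adjoint to $-\otimes_kk'$. Hence $\Hom_\D(U,Y)=0=\Hom_\D(Y,U')$ for all $U,U'$ as above, that is, $Y\in\Z(\T)$. The class of $Y$ in $K_0(\D)$ is $[k':k]$ times that of $M$, so $Y\neq0$.
\end{proof}

\section{Hom-configurations and simple-minded collections}\label{secsmc}

In this section we show that a Hom-configuration with fewer than $\kappa$ elements generates $\D$.

\begin{definition}
A \emph{simple-minded collection} in a triangulated category is a finite $\infty$-Hom-free set which generates it as a thick subcategory.
\end{definition}

In $D^b(\mod H)$ these are the $\Hom_{\leq0}$-configurations of \cite{BRT}, by \cite{IJ}.

\begin{thm}[\cite{Al,KY}]\label{tstructure}
If $\T$ is a simple-minded collection, then $\U=\Filt(\T[i]\mid i\geq0)$ and $\V=\Filt(\T[i]\mid i<0)$ form a bounded t-structure. Its heart $\Filt(\T)$ is a length category whose simple objects are the elements of $\T$.
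\end{thm}

As in \cite{CS}, an \emph{exceptional sequence} is a sequence of bricks $E_a\in\H$ without self-extensions such that $\Hom(E_a,E_b)=0=\Ext^1(E_a,E_b)$ for $a<b$. The Euler form is triangular on such a sequence, so it has at most $n$ terms. The thick subcategory it generates is admissible: its inclusion into $\D$ has both adjoints \cite{Bondal}.

Let $\T\subseteq\E$ be $w$-Hom-free and acyclic. By \ref{criterion}, any finite subset of $\bigcup_d\T_d$ can be ordered into an exceptional sequence, with $\T_i$ before $\T_j$ for $i<j$. In particular $|\T|\leq n$. Each $\W_d=\Filt(\T_d)$ is wide with set of simple objects $\T_d$ \cite{Ringel}, and $\thick(\T_d)$ consists of the sums of shifts of objects of $\W_d$.

\begin{lemma}\label{support}
Let $\H=\mod H$ and let $\T$ be a $w$-Hom-configuration. Then every simple module is a composition factor of a module in $\bigcup_d\T_d$.
\end{lemma}

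\begin{proof}
Otherwise some indecomposable projective $P$ has $\Hom(P,\T_d)=0$ for all $d$. Starting with $P$, repeatedly take the cokernel of a nonzero map from an element of $\T_0$. This ends with a quotient $N$ of $P$ such that $\Hom(\T_0,N)=0$. We have $\Hom(N,\T_0)=0$, and $\Hom(P,N)=\End(P)\neq0$. For $j\geq1$ the wide subcategory ${}^\perp\T_j$ contains $P$ and $\T_0$, hence $N$. So $0\neq N\in\Z(\T)$, contradicting \ref{maximal}.
\end{proof}

\begin{prop}\label{generate}
An acyclic $w$-Hom-configuration $\T$ generates $\D$ as a thick subcategory.
\end{prop}

\begin{proof}
Suppose not. The right orthogonal of $\thick(\T_0)$ then properly contains the admissible subcategory $\thick(\T_1,\dots,\T_w)$. So there is a nonzero $N\in\T_0^\perp$ which lies in ${}^\perp\T_j$ for all $j\geq1$.

Apply the left adjoint of the inclusion of $\thick(\T_0)$ to $N$, and take the degree zero component of the unit. This gives $f\colon N\to W_0$, with $W_0\in\W_0$, through which every map from $N$ to $\W_0$ factors. We claim that $K=\ker f$ is zero.

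Let $g\colon K\to W$ with $W\in\W_0$. Push $0\to K\to N\to N/K\to0$ out along $g$. Since $\Ext^1(W_0,W)\to\Ext^1(N/K,W)$ is onto, the result is the restriction of a sequence $0\to W\to E\to W_0\to0$, and $E\in\W_0$. We obtain a map $N\to E$ extending $g$. It factors through $f$, so $g=0$. Thus $\Hom(K,\T_0)=0$. Also $\Hom(\T_0,K)=0$, because $K\subseteq N$. For $j\geq1$ we have $K\in{}^\perp\T_j$, because this wide subcategory contains $N$ and $W_0$. Hence $K\in\Z(\T)=0$.

Dually, there is a map $W_1\to N$ with $W_1\in\W_1$ whose cokernel $K'$ satisfies $\Hom(\T_1,K')=0=\Hom(K',\T_1)$. It lies in $\T_0^\perp$ and in ${}^\perp\T_j$ for $j\geq2$, as $W_1$ and $N$ do. If $w=1$, then $K'$ has no nonzero injective summand, by \ref{support}. So in all cases $K'[1]\in\add\E$. Then $K'[1]\in\Z(\T)$ by \ref{criterion}, and $K'=0$.

Therefore $N$ is the image of a map $W_1\to W_0$. The sequence given by \ref{image} splits, because $\Ext^1(W_0,W_1)=0$. So $N$ is a summand of $W_0\oplus W_1$. As $\Hom(W_0,N)=0=\Hom(N,W_1)$, we get $N=0$, a contradiction.
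\end{proof}

\begin{thm}\label{smc}
For $\T\subseteq\E$ the following are equivalent:
\begin{enumerate}
\item $\T$ is a $w$-Hom-configuration with fewer than $\kappa$ elements;
\item $\T$ is a simple-minded collection in $\D$.
\end{enumerate}
In this case $\T$ is acyclic and has $n$ elements. All other $w$-Hom-configurations have exactly $\kappa$ elements.
\end{thm}

\begin{proof}
If (1) holds, then $\T$ is acyclic by \ref{deform}, hence finite. It is a simple-minded collection by \ref{criterion} and \ref{generate}.

Assume (2). By \ref{tstructure}, $\T$ gives a basis of $K_0(\D)$, so $|\T|=n$. Let $Y\in\Z(\T)\cap\add\E$. By \ref{criterion}, $\Hom(\U,Y)=0$ and $\Hom(Y,\V)=0$. The first equality gives $Y\in\V$, and the second then gives $Y=0$. So $\T$ is maximal. The last claim holds because $\D$ has at most $\kappa$ isomorphism classes of objects.
\end{proof}

By Zorn's lemma, configurations with $\kappa$ elements occur whenever $\H$ has a brick with self-extensions.

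\section{Sincere Hom-free sets}\label{secsincere}

We now show that the part of a finite configuration in degree $w$ is determined by the rest.

\begin{definition}
A $w$-Hom-free set $\S=\bigsqcup_{d<w}\S_d[d]$ is \emph{sincere} if $\bigcup_d\S_d$ has full support. For $\mod H$ this means that every simple module occurs as a composition factor. For $\coh\XX$ it means that some element has positive rank.
\end{definition}

For such a set we write $\W(\S)=(\S_0\cup\dots\cup\S_{w-1})^\perp$.

\begin{lemma}\label{length}
If $\S$ is sincere, then $\W(\S)$ is a length category containing no nonzero injective object of $\H$.
\end{lemma}

\begin{proof}
This is clear for modules. For sheaves, some $\S_d$ contains a vector bundle $E$, and since $\coh\XX$ is noetherian we need only consider descending chains. The functor $\Hom(E,-)$ is exact on torsion sheaves, and at each point $E$ maps onto some simple sheaf. So an indecomposable torsion sheaf in $E^\perp$ has length less than the weight of its point. There are finitely many such sheaves; let $T$ be their sum.

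Let $N_1\supseteq N_2\supseteq\cdots$ be a chain in $\W(\S)$. We may assume that the rank is constant, so that $N_1/N_j\in\add T$. Every $N_j$ then contains the common kernel of all maps $N_1\to T$. This kernel has finite colength in $N_1$, so the chain stops.
\end{proof}

\begin{thm}\label{sincere}
The assignment
\[
\beta(\S)=\S\sqcup\{S[w]\mid S\text{ is a simple object of }\W(\S)\}
\]
is a bijection from the sincere acyclic $w$-Hom-free sets in degrees $0,\dots,w-1$ to the finite $w$-Hom-configurations. Its inverse discards the objects of degree $w$.
\end{thm}

\begin{proof}
By \ref{length} and \ref{criterion}, $\beta(\S)$ is an $\infty$-Hom-free subset of $\E$. The subcategory $\thick(\S)$ is admissible, and its right orthogonal is $\thick\W(\S)$. So $\beta(\S)$ generates $\D$, by \ref{length}. The simple objects of $\W(\S)$ form a basis of the Grothendieck group of this orthogonal, which is a summand of $K_0(\D)$. Hence $\beta(\S)$ is finite, and \ref{smc} applies.

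Conversely, let $\T$ be a finite configuration and $\S$ its part in degrees less than $w$. By \ref{smc}, $\S$ is acyclic and the right orthogonal of $\thick(\S)$ is $\thick(\T_w)$. So $\T_w$ is the set of simple objects of $\W(\S)$. Suppose that $\S$ is not sincere. For modules, $\W(\S)$ then contains a nonzero injective. Some quotient of it lies in $\T_w$ and is injective, contradicting $\T\subseteq\E$. For sheaves, $\S$ is supported on finitely many points. The simple sheaves at all other points then lie in $\T_w$, contradicting finiteness.
\end{proof}

\section{Positive noncrossing partitions}\label{secnc}

In this section $\H=\mod H$. An exceptional module $E$ defines a reflection $s_E$ of $K_0(\D)$ with respect to the symmetrised Euler form. The reflections of the simple modules generate the Weyl group $W$ of $H$. Let $c$ be their product, in an order which makes the simple modules an exceptional sequence. Let $\ell_T$ be the reflection length, so that $\ell_T(c)=n$.

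\begin{definition}
A \emph{$w$-noncrossing partition} is a tuple $(u_0,\dots,u_w)$ in $W$ with $u_0\cdots u_w=c$ and $\sum_d\ell_T(u_d)=n$. It is \emph{positive} if $u_0\cdots u_{w-1}$ lies in no proper standard parabolic subgroup.
\end{definition}

We need the following known results.

\begin{thm}\label{coxeter}
\begin{enumerate}
\item \cite{IS,HK} The map $(E_a)\mapsto(s_{E_a})$ is a bijection from the exceptional sequences of length $n$ to the factorisations of $c$ into $n$ reflections.
\item \cite{HK} Two exceptional sequences generate the same wide subcategory if and only if their reflections have the same product. The simple objects of such a subcategory can be ordered into an exceptional sequence.
\item \cite[Theorem 1.4]{BDSW} If $u$ lies in a parabolic subgroup, so does every factor in a shortest factorisation of $u$ into reflections.
\end{enumerate}
\end{thm}

The map in the next theorem is the one used in \cite{BRT,CS,CSPP}.

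\begin{thm}\label{nc}
Order a finite $w$-Hom-configuration $\T$ into an exceptional sequence as in Section \ref{secsmc}, and put $u_d=\prod_{E\in\T_d}s_E$. Then $\T\mapsto(u_0,\dots,u_w)$ is a bijection onto the positive $w$-noncrossing partitions.
\end{thm}

\begin{proof}
By \ref{smc} and \ref{coxeter}(1), the tuple is a $w$-noncrossing partition. By \ref{coxeter}(2), $u_d$ and $\Filt(\T_d)$ determine each other, so the map is well defined and injective.

Suppose that $u_0\cdots u_{w-1}$ lies in the standard parabolic subgroup $W_J$. By \ref{coxeter}(3), so does $s_E$ for each $E\in\T_d$ with $d<w$. Then $2[E]=[E]-s_E[E]$ is supported on $J$. By \ref{sincere}, $W_J=W$. So the tuple is positive.

Now let $(u_0,\dots,u_w)$ be positive. Shortest factorisations of the $u_d$ combine into a factorisation of $c$, hence give an exceptional sequence divided into $w+1$ blocks. Let $\S_d$ be the set of simple objects in the wide subcategory generated by the block of $u_d$. By \ref{coxeter}(2) and \ref{criterion}, $\S=\bigsqcup_{d<w}\S_d[d]$ is $w$-Hom-free and acyclic, and $\S_d$ gives the product $u_d$. It is sincere, since otherwise all its reflections would lie in one proper standard parabolic subgroup. The configuration $\beta(\S)$ maps to a tuple beginning with $u_0,\dots,u_{w-1}$, and hence to the given one.
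\end{proof}

\section{Combinatorial configurations and simple-minded systems}\label{secriedtmann}

It remains to treat items (3) and (6) of \ref{main}.

\begin{definition}\label{defconf}
Let $\X$ be a $w$-Hom-free set in a triangulated category.
\begin{enumerate}
\item $\X$ is a \emph{$w$-combinatorial configuration} if each nonzero object $Z$ has $\Hom(Z,X[i])\neq0$ for some $X\in\X$ and $0\leq i<w$.
\item $\X$ is a \emph{$w$-simple-minded system} if the closure of $\X\cup\X[1]\cup\dots\cup\X[w-1]$ under extensions and direct summands is the whole category.
\end{enumerate}
When $w=1$ we omit it.
\end{definition}

Clearly (2) implies (1). In the presence of a Serre functor, one may replace $\Hom(Z,X[i])$ by $\Hom(X[i],Z)$ in (1). Direct summands are superfluous in (2); see \cite[Lemma 2.7]{Dugas} and \cite[Section 2]{CSP}.

Periodicity need not be assumed, by a theorem of Jin \cite[Theorem 6.2]{Jin}. We include a proof, as our bricks may have endomorphism rings larger than $k$.

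\begin{lemma}\label{periodic}
Every $w$-combinatorial configuration $\X$ in $\D$ satisfies $F\X=\X$.
\end{lemma}

\begin{proof}
Let $X,Y\in\X$ and let $f\colon Y\to FX$ be nonzero, with cocone $Z$. For $X'\in\X$ and $0\leq i<w$ we have an exact sequence
\begin{multline*}
\Hom(X'[i+1],Y)\to\Hom(X'[i+1],FX)\to\Hom(X'[i],Z)\\
\to\Hom(X'[i],Y)\to\Hom(X'[i],FX).
\end{multline*}
The last map is injective, since its source is $0$ or the division ring $\End(Y)$. The second term is dual to $\Hom(X[w-1-i],X')$, so it vanishes unless $i=w-1$ and $X'=X$. In that case the first map is onto, being dual to the injective map $\End(FX)\to\Hom(Y,FX)$, $g\mapsto gf$. So the middle term always vanishes. Hence $Z=0$ and $Y\simeq FX$.

Given $X\in\X$, some $\Hom(Y[i],FX)\simeq\Hom(X[w-i],Y)^*$ is nonzero, and necessarily $i=0$. So $FX\in\X$. Given $Y\in\X$, some $\Hom(X[i],Y[-1])$ is nonzero, and necessarily $i=w-1$. Then $\Hom(Y,FX)\neq0$, so $Y\in F\X$.
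\end{proof}

Thus each $w$-combinatorial configuration in $\D$ is the preimage of a $w$-Hom-free set in $\C$. The next theorem completes the proof of \ref{main}.

\begin{thm}\label{sms}
Let $\T$ be a $w$-Hom-free set in $\C$, and let $\X=\bigcup_{m\in\mathbb Z}F^m\T$. The following are equivalent:
\begin{enumerate}
\item $\T$ is a finite $w$-Hom-configuration;
\item $\T$ is a $w$-simple-minded system;
\item $\X$ is a $w$-combinatorial configuration with finitely many objects in each degree.
\end{enumerate}
\end{thm}

\begin{proof}
(1)$\Rightarrow$(2). By \ref{smc}, $\T$ gives a t-structure $(\U,\V)$ as in \ref{tstructure}. By \ref{hom}, $\Hom(F\U,\V[1])=0$, so $F\U\subseteq\U[1]$. By Serre duality,
\[
F\U=\{M\in\D\mid\Hom(X[i],M)=0\text{ for all }X\in\T,\ i<w\}.
\]
Let $\G$ be the closure of $\X\cup\dots\cup\X[w-1]$ in $\D$ under extensions and summands. It is stable under $F^{\pm1}$, and it suffices to show that $\G=\D$.

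Order $\T$ as $X_1,\dots,X_n$, with $\Hom(X_a,X_b[p])=0$ for $a<b$ and all $p$. Let $M\in\U$. Choose bases of the spaces $\Hom(X_1[i],M)$ over $\End(X_1)$, for $i<w$, and take the cone of the resulting map to $M$. As $X_1$ is exceptional, this cone receives no nonzero map from $X_1[i]$ with $i<w$. Repeat with $X_2,\dots,X_n$; the ordering ensures that the earlier vanishing is preserved. We obtain a triangle $G\to M\to M'\to G[1]$ with $G\in\V[w]$ and $M'\in F\U$. Since $M'[-1]\in\U$, we have
\[
G\in\U\cap\V[w]=\Filt(\T,\dots,\T[w-1])\subseteq\G.
\]

Now let $M$ be arbitrary. It lies in $\U[-j]\subseteq F^{-j}\U$ for large $j$. Iterating the construction and its translates by $F$, we get for each $m\geq0$ a triangle $G_m\to M\to M_m\to G_m[1]$ with $G_m\in\G$ and $M_m\in F^m\U\subseteq\U[m]$. As $\Lambda$ has finite global dimension, $\Hom(M,\U[m])=0$ for large $m$. Then $M$ is a summand of $G_m$.

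(2)$\Rightarrow$(3). The set $\X$ is a $w$-combinatorial configuration, so we need only show that $\T$ is finite. The simple $\Lambda$-modules form a simple-minded collection contained in $\E$. By \ref{smc} and the implication just proved, they form a $w$-simple-minded system in $\C$. Their shifts by $0,\dots,w-1$ are finitely many objects, so they can be built from a finite subset $\T'$ of $\T$. Then $\T'$ is a $w$-simple-minded system. In particular it is maximal, so $\T'=\T$.

(3)$\Rightarrow$(1). The set $\T=\X\cap\E$ is finite, and $\Z(\T)=0$.
\end{proof}

\begin{ex}
The finiteness conditions cannot be removed. Let $\H=\coh\mathbb P^1$ and $w=1$, and split the closed points into two nonempty sets $\Pi_0$ and $\Pi_1$. Put
\[
\T=\{k(x)\mid x\in\Pi_0\}\cup\{k(y)[1]\mid y\in\Pi_1\}.
\]
A line bundle $L$ maps to $k(x)$, and $L[1]$ maps to $k(y)[1]$. If $N$ is a torsion sheaf at $z$, then in $\C$ both $N$ and $N[1]$ map to both $k(z)$ and $k(z)[1]$. So the preimage of $\T$ is a combinatorial configuration. It is not a simple-minded system, since it only generates torsion objects.
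\end{ex}

\section{Configurations over self-injective algebras}\label{secself}

From now on $k$ is algebraically closed and $A$ is a finite-dimensional self-injective algebra. Let $\S=\{X_1,\dots,X_m\}$ be a finite Hom-free set in $\smod A$. Simple-minded systems are of this form, because finitely many of their elements already generate the simple modules.

By a \emph{complete algebra} we mean the quotient $B$ of the completed path algebra of a finite quiver by a closed ideal contained in the square of the arrow ideal. We write $J$ for its radical, and $\nil B$ for the category of finite-dimensional left modules killed by a power of $J$. The algebra in the next proposition is a noncommutative deformation algebra of $\S$ in the spirit of \cite{Eriksen}; compare also \cite{Fushimi}.

\begin{prop}\label{functor}
There is a complete algebra $B$, with simple modules $S_1,\dots,S_m$, and an exact $k$-linear functor $\Phi\colon\nil B\to\mod A$ with $\Phi S_i=X_i$, such that for all $N,N'\in\nil B$:
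\begin{enumerate}
\item $\Hom_B(N,N')\to\sHom_A(\Phi N,\Phi N')$ is surjective;
\item $\Ext^1_{\nil B}(N,N')\to\Ext^1_A(\Phi N,\Phi N')$ is bijective.
\end{enumerate}
The essential image of $\Phi$ in $\smod A$ is $\Filt(\S)$.
\end{prop}

\begin{proof}
The spaces $\Ext^\bullet_A(X_i,X_j)$ form a minimal strictly unital $A_\infty$-category $E$. The homotopy category $H^0\operatorname{Tw}E$ of its twisted complexes is the triangulated subcategory of $D^b(\mod A)$ generated by $\S$ (see \cite[Chapter I]{Seidel}).

Let $E'$ be spanned by the identity morphisms and all elements of positive degree. The operation $\mu_p$ has degree $2-p$, so it sends elements of positive degree to elements of degree at least $2$. By strict unitality, $E'$ is therefore an $A_\infty$-subcategory. We obtain a triangle functor $\Phi\colon H^0\operatorname{Tw}E'\to D^b(\mod A)$.

The objects $S_i$ of $E'$ form a simple-minded collection in $H^0\operatorname{Tw}E'$. By \ref{tstructure}, its heart is a length category with simple objects $S_i$, and with finite-dimensional $\Hom$ and $\Ext^1$ spaces. By Gabriel's description of such categories \cite{Gabriel}, the heart is $\nil B$ for a complete algebra $B$. The functor $\Phi$ restricts to an exact functor from the heart to $\mod A$.

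Compose $\Phi$ with the quotient functor $D^b(\mod A)\to\smod A$. The induced map
\[
\Hom(N,N'[p])\to\sHom_A(\Phi N,\Phi N'[p])
\]
is bijective for all $p\geq0$ when $N$ and $N'$ are simple. By the five lemma and induction on length, it is surjective for $p=0$ and bijective for $p\geq1$, for all $N,N'$ in the heart. This gives (1) and (2). By (2), the essential image is closed under extensions, which gives the last claim.
\end{proof}

\begin{proof}[Proof of \ref{main2}(1)]
Suppose that $\S$ is a simple-minded system. Then $\Omega X_i\simeq\Phi N_i$ in $\smod A$ for some $N_i$. By \ref{functor}(2), the isomorphism $X_i\to\Phi N_i[1]$ comes from an exact sequence $0\to N_i\to P_i\to S_i\to0$. So $\Phi P_i$ is a projective $A$-module. By \ref{functor}(2) again, $P_i$ is both projective and injective in $\nil B$.

Thus $\bigoplus_iP_i$ is a projective generator of $\nil B$ which is also injective. It follows that $B$ is finite-dimensional and self-injective, and that $\Phi$ preserves projectives. Hence $\Phi$ induces a dense triangle functor $\smod B\to\smod A$. It is fully faithful, because
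\[
\sHom_B(N,N')\simeq\Ext^1_B(N,\Omega N')\simeq\Ext^1_A(\Phi N,\Phi\Omega N')\simeq\sHom_A(\Phi N,\Phi N').
\]
Finally $\Phi\simeq\Phi(B)\otimes_B-$, and $\Phi(B)$ is projective over $B$ since $\Phi$ is exact.
\end{proof}

For the second part we study the size of $B$. We say that $B$ has \emph{linear growth} if there is a constant $c$ with $\dim B/J^r\leq cr$ for all $r\geq1$.

\begin{lemma}\label{tame}
If $A$ is tame, then $B$ has linear growth.
\end{lemma}

\begin{proof}
We show that $\dim e_j(J^r/J^{r+1})e_i\leq2$ for all vertices $i,j$ and all $r\geq1$. Otherwise, choose a three-dimensional subspace $V$ of this space. It is a semisimple submodule of $N=Be_i/J^{r+1}e_i$. For each line $l\subseteq V$ put $N_l=N/l$.

An isomorphism $N_l\to N_{l'}$ lifts to an automorphism of $N$, and automorphisms of $N$ act on $J^rN$ by scalars. So the local modules $N_l$ are pairwise non-isomorphic. The sequence $0\to S_j\to N\to N_l\to0$ does not split, so $\Phi N_l$ is not projective, by \ref{functor}(2). By \ref{functor}(1), its stable endomorphism ring is a nonzero quotient of the local ring $\End(N_l)$. So $\Phi N_l$ is the sum of an indecomposable and a projective module. An isomorphism $\Phi N_l\simeq\Phi N_{l'}$ and its inverse lift to maps between $N_l$ and $N_{l'}$ whose composites are invertible, so it forces $l=l'$.

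Now $\Phi N_l=\Phi N/(l\otimes X_j)$ is an algebraic family of $A$-modules on an affine chart $k^2$ of $\mathbb P(V)$. Since $A$ is tame, all its members occur in finitely many families parametrised by curves or points. For each such parameter space $C$, the pairs in $k^2\times C$ giving isomorphic modules form a constructible set. This set projects injectively to $C$, so it has dimension at most one. Finitely many such sets cannot project onto $k^2$, a contradiction.
\end{proof}

The next lemma is a complete analogue of a result of Small, Stafford and Warfield on affine algebras of Gelfand--Kirillov dimension one \cite{SSW}.

\begin{lemma}\label{lattice}
Let $B$ be an infinite-dimensional complete algebra of linear growth. Then $B$ has a prime quotient $R$, by a closed ideal, which is free of finite nonzero rank as a right $k[[t]]$-module for some $t$ in its radical.
\end{lemma}

\begin{proof}
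We use that finitely generated submodules are closed. A closed left ideal has finite codimension if and only if it contains some $J^r$.

Suppose that the closure of the union of a chain of closed left ideals contains $J^r$. Then $J^r\subseteq U+J^{r+1}$ for some member $U$ of the chain. Iterating gives $J^r\subseteq U$. So Zorn's lemma applies to closed ideals of infinite codimension, and to closed left ideals of infinite codimension.

Let $R$ be the quotient of $B$ by a maximal closed ideal of infinite codimension, and write $J$ for its radical too. If $aRb=0$ with $a,b\neq0$, then the closed ideals generated by $a$ and $b$ contain some $J^r$. This gives $J^{2r}=0$, which is absurd. So $R$ is prime.

Let $M$ be the quotient of $R$ by a maximal closed left ideal of infinite codimension. Then $M$ is faithful. Every nonzero submodule of $M$ contains a nonzero cyclic one, so it contains some $J^rM$ and has finite codimension. In particular $M$ is noetherian. Note also that $\dim M/J^rM\geq r$ for all $r$.

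Suppose that $N=R(m_1,\dots,m_\rho)$ has finite codimension $e$ in $M^\rho$; this is possible for $\rho=1$. Then
\[
\rho r-e\leq\dim N/J^rN\leq\dim R/J^r\leq cr\qquad\text{for all }r,
\]
so $\rho\leq c$. Take $\rho$ maximal, and let $U$ be the annihilator of $(m_1,\dots,m_\rho)$. If $Um\neq0$ for some $m\in M$, then $R(m_1,\dots,m_\rho,m)$ has finite codimension in $M^{\rho+1}$, contradicting maximality. So $UM=0$. Hence $U=0$ and $R\simeq N$.

Thus $R$ is prime and left noetherian. By Goldie's theorem, the nonzero ideal $J$ contains a regular element $t$, and $Rt$ is an essential left ideal. Viewed inside $M^\rho$, it meets each of the $\rho$ copies of $M$ nontrivially, so it has finite codimension. The right $k[[t]]$-module $R$ is torsion-free and separated, and $R/Rt$ is finite-dimensional. It is therefore free of finite rank.
\end{proof}

\begin{prop}\label{nocurve}
If $\S$ is a combinatorial configuration, then no infinite-dimensional quotient of $B$ by a closed ideal has linear growth.
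\end{prop}

\begin{proof}
Otherwise take $R$ and $t$ as in \ref{lattice}, and put $N_r=R/Rt^r\in\nil B$. Right multiplication by $t$ is an endomorphism of $N_r$.

Left multiplication by the paths of length $\ell$ defines a $k[[t]]$-linear map from $R$ to a finite sum of copies of $R$. It is injective, because $R$ is prime and its radical is not nilpotent. By the Smith normal form, there is a constant $c_\ell$ such that
\begin{equation}\label{socle}
\{x\in N_r\mid J^\ell x=0\}\subseteq N_rt^{r-c_\ell}\qquad\text{for all }r\geq c_\ell.
\end{equation}
In particular the socles of the $N_r$ have bounded dimension.

By exactness of $\Phi$, the module $L=\varprojlim\Phi N_r$ over $A[[t]]$ is free of finite rank over $k[[t]]$, and $L/t^rL=\Phi N_r$. Put $K=k((t))$, $L_K=L\otimes_{k[[t]]}K$ and $X=\bigoplus_iX_i$.

We first show that $\sHom_{A\otimes K}(X\otimes K,L_K)=0$. Let $Q^\bullet$ be a complete projective resolution of $X$. Then $C=\Hom_A(Q^\bullet,L)$ is a complex of free $k[[t]]$-modules of finite rank, and $H^0(C/t^rC)=\sHom_A(X,\Phi N_r)$. The dimension of this space is at least $r$ times the rank of $H^0(C)$. By \ref{functor}(1) it is at most the dimension of the socle of $N_r$, which is bounded. So $H^0(C)$ has rank zero, as claimed.

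Next we show that $L_K$ is not projective. If it were, multiplication by some $t^s$ on $L$ would factor through $A\otimes_kL$. Put $r=s+1$. Then $t^s$ kills $\Ext^1_A(\Phi N_r,-)$, and hence $\Ext^1_{\nil B}(N_r,-)$, by \ref{functor}(2). So the nonzero endomorphism $t^s$ of $N_r$ lifts along $N_{r'}\to N_r$, for every $r'\geq r$. Choose $\ell$ with $J^\ell N_r=0$ and take $r'\geq r+c_\ell$. By \eqref{socle}, every composite $N_r\to N_{r'}\to N_r$ is zero, a contradiction.

In the scheme of $A$-modules $M$ of dimension $\dim_KL_K$, the condition $\sHom(X,M)=0$ is open, and being non-projective is closed. The resulting locally closed subscheme has a $K$-point, so it has a $k$-point. This contradicts the assumption on $\S$.
\end{proof}

\begin{proof}[Proof of \ref{main2}(2)]
Let $\S$ be a finite combinatorial configuration. By \ref{tame} and \ref{nocurve}, $B$ is finite-dimensional. So $\Phi\simeq\Phi(B)\otimes_B-$ has a right adjoint $G$. For $M\in\mod A$, the counit $\Phi GM\to M$ is a right $\Filt(\S)$-approximation in $\smod A$, by \ref{functor}.

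The subcategory $\Filt(\S)$ is closed under extensions, and under summands by \cite[Lemma 2.7]{Dugas}. So $M$ has a minimal right approximation, and by Wakamatsu's lemma its cone $Z$ satisfies $\sHom(\S,Z)=0$. Hence $Z=0$ and $M\in\Filt(\S)$.
\end{proof}

For $w=1$, the category $\C$ is the stable category of the trivial extension of $\Lambda$ \cite{Keller}. Combining \ref{main} with \ref{main2}(1), we obtain an extension of the comparison with \cite{BLR} made in \cite{CS}.

\begin{cor}
Let $A$ be the trivial extension of a hereditary or canonical algebra with $n$ simple modules, of any representation type. Every finite maximal Hom-free set in $\smod A$, and in particular every finite combinatorial configuration, is a simple-minded system. It is the image under a stable equivalence of the simple modules of a self-injective algebra with $n$ simple modules.
\end{cor}

\begin{remark}\label{remains}
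The last proof uses tameness only to show that $B$ is finite-dimensional. Together with the proof of \ref{main2}(1), it shows that for any self-injective $A$ a finite combinatorial configuration is a simple-minded system if and only if $B$ is finite-dimensional. In a counterexample to Zhang's conjecture, $A$ would be wild and $B$ would be infinite-dimensional, with no infinite-dimensional quotient of linear growth. We have not been able to exclude this.
\end{remark}

\end{document}
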